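\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, geometry, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\QZ}{\mathbb{Q}_\ell/\mathbb{Z}_\ell}
\newcommand{\Ztr}{\mathbb{Z}_{\mathrm{tr}}}
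\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[$SK_1$ over Function Fields of Surfaces]{The Vanishing of $SK_1$ over Function Fields of Surfaces over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16K20, 19B99, Secondary 14C25, 14F42}

\begin{abstract}
Suslin's vanishing conjecture predicts that the reduced Whitehead group $SK_1(A)$ of a central simple algebra is trivial over a field of cohomological dimension 3. We prove it over the function field of any surface over a finite field, for all algebras of index prime to the characteristic. Equivalently, a $K_1$-zero-cycle on the Severi-Brauer variety of such an algebra is determined by its norm. Using the $K$-theory of orders, we represent a class in $SK_1(A)$ by an element congruent to 1 along the ramification divisor. This element defines a family of curves on which $A$ is unramified. The theorem of Kerz and Saito on Kato's conjecture then shows that the class is zero.
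\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a central simple algebra over a field $F$. The known descriptions of zero-cycles with coefficients on the homogeneous varieties attached to $A$ are expressed through the group $K_1(A)=A^\times/[A^\times,A^\times]$. Merkurjev and Suslin \cite{MS} identified this group with the group $A_0(\SB(A),K_1)$ of $K_1$-zero-cycles on the Severi-Brauer variety. For $A$ of index 4, McFaddin \cite{McF} showed that $A_0(\SB_2(A),K_1)$ consists of the pairs $(x,\alpha)\in K_1(A)\times F^\times$ with $\Nrd(x)=\alpha^2$. In both cases the cycles of norm 1 form the reduced Whitehead group
$$SK_1(A)=\ker\big(\Nrd: K_1(A)\to F^\times\big).$$
To make these descriptions explicit over a given field, one therefore has to know whether every element of reduced norm 1 is a product of commutators. This is the Tannaka-Artin problem.

The answer is yes if the index is square-free or $F$ is a number field \cite{Wang}, and also if $F$ has cohomological dimension at most 2 \cite{Yan}. Platonov \cite{Pla} found counterexamples in cohomological dimension 4. Suslin \cite{Sus} asked whether $SK_1(A)$ vanishes in the remaining dimension 3 when the index is the square of a prime. The assertion for arbitrary index is now known as a conjecture of Suslin (see \cite{Pei}). It is distinct from his conjecture on the generic nontriviality of $SK_1$. It holds in index 4, by theorems of Rost \cite[\S 17]{KMRT} and Merkurjev \cite{Mer}. The other results we know of depend on a henselian valuation. They treat certain henselian fields \cite{Som}, two-dimensional local fields \cite{Mat}, and algebras of prime exponent $\ell\neq p$ over function fields of $p$-adic curves containing the $\ell^2$-th roots of unity \cite{Bha}. For a field such as $\F_q(x,y)$, the conjecture appears to have been open already in index 9.

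We prove the conjecture for the two-dimensional global fields of positive characteristic. No condition is placed on the exponent, on the size of the index, or on roots of unity.

\begin{thm*}$\operatorname{(\ref{thm:main})}$
Let $F$ be a field of transcendence degree at most 2 over $\F_p$, and let $A$ be a central simple $F$-algebra of index prime to $p$. Then $$SK_1(A)=0.$$
\end{thm*}

It follows that $A_0(\SB(A),K_1)\simeq\Nrd(A^\times)$, and that $R$-equivalence on the $F$-points of $\mathbf{SL}_1(A)$ is trivial. Platonov's examples show that the bound on the transcendence degree cannot be raised. We do not settle the conjecture for arbitrary fields of cohomological dimension 3.

In Section 2, we choose a surface $X$ with function field $F$ and a divisor $D$ containing the ramification of $A$. We also express elements of $K_1(A)$ through families of curves on $X$.

In Section 3, we prove a descent statement for Suslin homology over a finite field. It says that a class vanishes as soon as a cycle representing it vanishes on a smooth cover with geometrically connected fibers. We deduce it from work of Suslin-Voevodsky, Kerz-Saito, Geisser, and Kelly-Saito.

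In Section 4, we show that every class in $SK_1(A)$ contains an element congruent to 1 along $D$, outside of finitely many points where $A$ is locally split. The proof compares algebraic and \'etale $K$-theory for an order of finite global dimension.

In Section 5, we attach to such an element a two-parameter family of curves on which $A$ is unramified. On each of these curves, $A$ is split by a regular extension of the base field. The descent statement of Section 3 then gives the theorem.

\section{Preliminaries and Notation}

If $A$ is a central simple $F$-algebra and $E/F$ is a field extension, we put $A_E=A\otimes_FE$. The reduced dimension identifies $K_0(A_E)$ with $\ind(A_E)\Z\subset\Z$. The group $SK_1(A)$ depends only on the Brauer class of $A$, and it is killed by $\ind(A)$. It is the direct sum of the groups attached to the primary components of $A$ \cite[\S 23]{Dra}. We write $K$-groups additively, and $M\{\ell\}$ denotes the $\ell$-primary torsion of an abelian group $M$. Cohomology of schemes is \'etale cohomology. Smooth schemes are separated and of finite type.

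\subsection{Models and Ramification}\label{ss:model}

The following data are fixed until Theorem~\ref{thm:main}. The field $k$ is finite of characteristic $p$, and $\ell\neq p$ is a prime. The field $F$ is the function field of a smooth projective geometrically connected surface $X$ over $k$. The algebra $A$ is central simple over $F$, and its index $n$ is a power of $\ell$.

After blowing up $X$, we may choose a nonempty strict normal crossings divisor $D=D_1\cup\dots\cup D_r$ and a class
$$\alpha\in H^2(X\setminus D,\mu_n)$$
whose image in $\operatorname{Br}(F)$ is the class of $A$. For a closed point $z\in X$, put $X_z^h=\Spec\mathcal O_{X,z}^h$. We call $z$ a \emph{split point} if it is a smooth point of $D$ and $\alpha$ vanishes on $X_z^h\setminus D$.

\begin{lem}\label{lem:affine}
There is an affine open subscheme $U\subset X$ such that $Q=D\setminus U$ is a finite set of split points.
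\end{lem}

\begin{proof}
Let $\chi_i\in H^1(D_i\setminus \operatorname{Sing}D,\Z/n)$ be the residue of $\alpha$. By the Chebotarev density theorem, $\chi_i$ vanishes at some closed point $z_i$. The Gysin sequence on $X_{z_i}^h$ reads
$$H^2(k(z_i),\mu_n)\to H^2(X^h_{z_i}\setminus D,\mu_n)\to H^1(k(z_i),\Z/n).$$
Its first term is zero, so $z_i$ is a split point.

Choose an ample line bundle $\mathcal L$ on $X$ with $\deg(\mathcal L|_{D_i})=m_i\deg(z_i)$ for some integers $m_i>0$. The line bundle $\mathcal L|_D(-\sum m_iz_i)$ has degree zero on every component of $D$. It has finite order because $k$ is finite. Hence, for all sufficiently divisible $e$, the bundle $\mathcal L^{e}|_D$ has a section with divisor $\sum em_iz_i$. By Serre vanishing, this section extends to $X$ when $e$ is large. Let $U$ be the locus where the extension does not vanish.
\end{proof}

We fix such a $U$. Let $R_0=\mathcal O(U)$, let $I_0\subset R_0$ be the ideal of $D\cap U$, and set
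$$R=(1+I_0)^{-1}R_0,\qquad I=I_0R.$$
Then $I$ lies in the Jacobson radical of $R$, and $R/I=\mathcal O(D\cap U)$.

\subsection{Divisors with Coefficients}

The constructions below are a form of the twisted cycle complex of Kahn and Levine \cite{KL}, with parameters taken over $k$ rather than over $F$. We refer to \cite{MVW} for presheaves with transfers.

For a smooth $k$-scheme $T$, let $\cZ(T)$ be the free abelian group on the prime divisors of $X\times T$ which contain no fiber of $X\times T\to T$. This is the presheaf with transfers $z_{equi}(X,1)$ of \cite[Lecture 16]{MVW}. An elementary correspondence $C\subset T'\times T$ acts by pulling a divisor back to $X\times C$ and pushing it forward to $X\times T'$. For $Z\in\cZ(T)$, we write $Z_F$ for the restriction of $Z$ to $T_F=\Spec F\times_kT$.

\begin{defn}
A divisor $\sum m_y\,y$ on an $F$-scheme of finite type is \emph{admissible} if $m_y\in K_0(A_{F(y)})$ for every $y$. We denote by $\cZ_A(T)$ the group of those $Z\in\cZ(T)$ for which $Z_F$ is admissible.
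\end{defn}

\begin{lem}\label{lem:transfers}
The groups $\cZ_A(T)$ form a subpresheaf with transfers of $\cZ$. The quotient presheaf $\cZ/\cZ_A$ is killed by $n$.
\end{lem}

\begin{proof}
The second assertion is clear. Let $Y=\SB(A)$. The degrees of zero-cycles on $Y_E$ are the multiples of $\ind(A_E)$. Thus a divisor supported on a closed subset $V$ of codimension one is admissible if and only if it is the push-forward of a cycle on $Y\times_FV$. This property is preserved by finite push-forward.

Now let $C\subset T'\times T$ be an elementary correspondence, and let $h:C_F\to T_F$ be the projection. Let $Z\in\cZ_A(T)$, let $V$ be the support of $Z_F$, and let $\tilde Z$ be a cycle on $Y\times_FV$ lifting $Z_F$. Since $T_F$ is smooth, $\tilde Z$ has a refined pull-back, which is a cycle class on $Y\times_Fh^{-1}(V)$. It pushes forward to the class of $h^*Z_F$ on $h^{-1}(V)$ \cite[\S 8.1]{Ful}. As $h^{-1}(V)$ has codimension one in $C_F$, this is an equality of cycles. Hence $h^*Z_F$ is admissible.
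\end{proof}

Let $\Delta^m=\Spec k[t_0,\dots,t_m]/(\sum t_i-1)$, and let $\partial=\sum(-1)^i\partial_i$ be the alternating sum of the restrictions to the faces $t_i=0$. Let $u=-t_0/t_1$, a rational function on $\Delta^1$. For an admissible divisor on $\Delta^1_F$ which avoids the two vertices, put
$$\rho\Big(\sum m_y\,y\Big)=\sum N_{F(y)/F}\big(u(y)\cdot m_y\big)\in K_1(A).$$
Here the dot is the product $K_1(F(y))\times K_0(A_{F(y)})\to K_1(A_{F(y)})$. Setting $\rho(Z)=\rho(Z_F)$, we obtain a homomorphism $\rho:\cZ_A(\Delta^1)\to K_1(A)$. The next lemma adapts a computation of Nesterenko and Suslin \cite{NS}.

\begin{lem}\label{lem:rho}
\begin{enumerate}
\item If $Z\in\cZ_A(\Delta^2)$, then $\rho(\partial Z)=0$.
\item Let $a\in A^\times$ and $g=\Nrd(t_0+t_1a)$. The divisor of $g$ on $\Delta^1_F$ is admissible, and $\rho(\dv g)=[a]$.
\end{enumerate}
\end{lem}

\begin{proof}
For a regular proper curve $C$ over $F$, localization \cite{Qui} gives residue maps $\delta_y:K_{i+1}(A_{F(C)})\to K_i(A_{F(y)})$. They satisfy the reciprocity law $\sum_yN_{F(y)/F}\circ\delta_y=0$. For $b\in A_{F(C)}^\times$ we have $\delta_y[b]=v_y(\Nrd b)$. For $\xi\in K_j(F(C))$ and $\eta\in K_*(A_{F(C)})$ we have
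$$\delta_y(\xi\cdot\eta)=\begin{cases}\delta_y(\xi)\cdot\eta(y)&\text{if $\eta$ comes from $K_*(A\otimes\mathcal O_{C,y})$,}\\ (-1)^j\,\xi(y)\cdot\delta_y(\eta)&\text{if $\xi$ comes from $K_j(\mathcal O_{C,y})$.}\end{cases}$$

(1) We may assume that $Z_F$ is $m$ times an integral curve. This curve passes through no vertex, because $Z$ contains no fiber. Let $C$ be its regular proper model. Put $f_0=-t_0/t_2$, $f_1=-t_1/t_2$, and
$$\theta=\{f_0,f_1\}=\{f_0,-t_1/t_0\}\in K_2(F(C)).$$
Let $y\in C$ be a point at infinity. If $t_2$ is regular at $y$, then $-t_1/t_0$ takes the value 1 at $y$, so $\delta_y\theta=0$. Otherwise $w=f_0+f_1=1-1/t_2$ takes the value 1 at $y$. Since $\{f_0/w,f_1/w\}=0$, we again get $\delta_y\theta=0$.

At any other point $y$, at most one of the $t_i$ vanishes, and $\delta_y\theta=0$ if none does. According as $t_0$, $t_1$ or $t_2$ vanishes, $\delta_y\theta$ is the class of
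$$(-t_1/t_2)^{v_y(t_0)},\qquad(-t_0/t_2)^{-v_y(t_1)},\qquad\text{or}\qquad(-t_0/t_1)^{v_y(t_2)}.$$
The class $m\in K_0(A_{F(C)})$ comes from $K_0(A\otimes\mathcal O_{C,y})$ for every $y$. By the projection formula, the reciprocity law for $\theta\cdot m$ therefore says that $\rho(\partial Z)=0$.

(2) Let $b=t_0+t_1a$. The divisor of $g$ is admissible because $v_y(g)=\delta_y[b]$. We apply the reciprocity law to $u\cdot[b]$ on the projective line. The residue is $[a]$ at the vertex $t_0=0$, and it is zero at the other vertex. It is zero at infinity, where $u=1$. At any remaining point $y$ it is $-u(y)\cdot v_y(g)$.
\end{proof}

\section{Suslin Homology and Descent over Finite Fields}

Over an algebraically closed field, Suslin homology with coefficients in $\Z/n$ satisfies descent for all smooth surjections. Over a finite field, the failure of descent is accounted for by the fields of constants. This principle is formulated in \cite{KeS}, and we use it in the form of Theorem~\ref{thm:input} below.

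If $P$ is a chain complex of presheaves with transfers, concentrated in nonnegative degrees, we write $P(\Delta^\bullet)$ for the total complex of its values on the simplices. For a smooth $k$-scheme $V$ we put
$$C(V)=(\Ztr(V)/n)(\Delta^\bullet),\qquad \bar C(V)=(\Ztr(V_{\bar k})/n)(\Delta^\bullet_{\bar k}),$$
the second complex being formed over $\bar k$. The Frobenius $\varphi$ permutes the elementary correspondences over $\bar k$. Its orbits are finite and correspond to the elementary correspondences over $k$. Hence there is an exact sequence, natural in $V$,
\begin{equation}\label{eq:frob}
0\to C(V)\to\bar C(V)\xrightarrow{1-\varphi}\bar C(V)\to\bar C(V)_\varphi\to0.
\end{equation}
The homology of the last complex is Geisser's Kato-Suslin homology \cite[\S 8]{Gei}.

\begin{thm}\label{thm:input}
\begin{enumerate}
\item \emph{(\cite{SV}; see also \cite{KeS})} Let $P$ be a chain complex over $\bar k$, in nonnegative degrees, whose terms have the form $\Ztr(V)/n$ with $V$ smooth. If $P$ is exact for the \'etale topology, then $P(\Delta^\bullet_{\bar k})$ is acyclic.
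\item \emph{(\cite{KS}, \cite{Gei}; stated in this form in \cite[\S 1]{KeS})} For every smooth $k$-scheme $V$, we have $H_i(\bar C(V)_\varphi)=0$ for $i>0$. The group $H_0(\bar C(V)_\varphi)$ is the free $\Z/n$-module on $\pi_0(V)$.
\end{enumerate}
\end{thm}

Part (2) rests on the proof of Kato's conjecture by Kerz and Saito. Note that $V$ need not be proper.

For a smooth morphism $W\to T$ of smooth $k$-schemes, let $W^j$ be the $j$-fold fiber product over $T$, with $W^0=T$. Let $\check C(W/T)$ denote the augmented \v Cech complex
$$\cdots\to\Ztr(W^2)/n\to\Ztr(W)/n\to\Ztr(T)/n.$$

\begin{lem}\label{lem:cech}
Suppose that $T$ is connected, that $W\to T$ is smooth and surjective, and that its generic fiber has a geometrically connected component. Then $\check C(W/T)(\Delta^\bullet)$ is acyclic.
\end{lem}

\begin{proof}
By \eqref{eq:frob}, it suffices to show that the total complexes of $\bar C(W^\bullet)$ and $\bar C(W^\bullet)_\varphi$ are acyclic.

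The complex $\check C(W_{\bar k}/T_{\bar k})$ is exact for the \'etale topology. For \'etale covers this is \cite[Prop. 6.12]{MVW}. The proof given there uses only that the cover acquires a section over any $T_{\bar k}$-scheme which is finite over a strictly henselian local scheme, and smooth surjections have this property. The first total complex is thus acyclic by Theorem~\ref{thm:input}(1).

By Theorem~\ref{thm:input}(2), the second is quasi-isomorphic to the complex $\Z/n[\pi_0(W^\bullet)]$. Let $\Pi$ be the set of connected components of the geometric generic fiber of $W\to T$. Every component of $W^j$ dominates $T$, so $\pi_0(W^j)$ is the set of orbits of the absolute Galois group of $k(T)$ on $\Pi^j$. By hypothesis this group fixes some $\pi\in\Pi$. The maps $(\pi_1,\dots,\pi_j)\mapsto(\pi,\pi_1,\dots,\pi_j)$ induce a contracting homotopy.
\end{proof}

\begin{prop}\label{prop:descent}
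Let $\mathcal F$ be a presheaf with transfers over $k$ which is killed by $n$. Let $\xi\in\mathcal F(\Delta^m)$ satisfy $\partial_i\xi=0$ for all $i$. Suppose that for every point $s\in\Delta^m$ there is a smooth morphism $W\to\Delta^m$ such that $\xi|_W=0$ and the fiber $W_s$ has a geometrically connected component. Then $\xi\in\partial\,\mathcal F(\Delta^{m+1})$.
\end{prop}

\begin{proof}
Smooth morphisms are open and $\Delta^m$ is quasi-compact. Taking a finite disjoint union, we may therefore choose a single smooth surjection $W\to\Delta^m$ with $\xi|_W=0$ whose fiber over the generic point of every face $\sigma$ has a geometrically connected component. Here we count $\Delta^m$ itself as a face. Put $W_\sigma=W\times_{\Delta^m}\sigma$, and let $P$ be the total complex of
$$\bigoplus_{\dim\sigma=0}\check C(W_\sigma/\sigma)\to\cdots\to\bigoplus_{\dim\sigma=m-1}\check C(W_\sigma/\sigma)\to\check C(W/\Delta^m).$$
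The maps are induced by the inclusions of faces, with the usual incidence signs. By Lemma~\ref{lem:cech}, the complex $P(\Delta^\bullet)$ is acyclic.

We have $P_0=\Ztr(\Delta^m)/n$. The term $P_1$ is the sum of $\Ztr(W)/n$ and of the $\Ztr(\sigma)/n$ with $\dim\sigma=m-1$. The morphism $P_0\to\mathcal F$ defined by $\xi$ vanishes on the image of $P_1$. It thus induces a chain map $P(\Delta^\bullet)\to\mathcal F(\Delta^\bullet)$.

For each face $\sigma$, the standard isomorphism $\iota_\sigma:\Delta^{\dim\sigma}\to\sigma$ is an element of total degree $m$ in $P(\Delta^\bullet)$. Its simplicial boundary is the alternating sum of the inclusions of the facets of $\sigma$. Hence, with suitable signs, $\sum_\sigma\pm\iota_\sigma$ is a cycle, and it maps to $\xi$. This cycle is a boundary, so $\xi$ is a boundary as well.
\end{proof}

\section{Reduction to Principal Units}

The aim of this section is Proposition~\ref{prop:red}, which provides representatives for $SK_1(A)$ that are congruent to 1 modulo $I$. We first construct a suitable order, by the method of splitting ramification on a stack used by Lieblich \cite{Lie1,Lie2}.

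\begin{lem}\label{lem:order}
There is an $R$-order $\Lambda$ of finite global dimension in a central simple algebra Brauer-equivalent to $A$.
\end{lem}

\begin{proof}
Let $\mathcal U\to U$ be the stack obtained by extracting an $n$-th root of each divisor $D_i\cap U$. It is a smooth tame Deligne-Mumford surface, and the Brauer class of $\alpha$ extends to it \cite[\S 3.2]{Lie1}. Consider the abelian category of coherent sheaves on $\mathcal U$ twisted by this class. It contains a locally free sheaf $\mathcal V\neq0$, namely the double dual of any object which is nonzero at the generic point.

Since $\mathcal U$ is tame and $U$ is affine, $\Gamma(\mathcal U,-)$ is exact and takes coherent sheaves to finite $R_0$-modules. Locally free twisted sheaves are therefore projective objects. Let $\mathcal L_i$ be the tautological $n$-th root of $\mathcal O(D_i)$, and put
$$\mathcal P=\bigoplus_{0\le e_1,\dots,e_r<n}\mathcal V\otimes\mathcal L_1^{e_1}\otimes\cdots\otimes\mathcal L_r^{e_r}.$$
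Locally on $U$, a coherent sheaf on $\mathcal U$ is a $(\Z/n)^r$-graded module, and $\Hom(\mathcal P,\mathcal M)$ is the sum of all graded pieces of $\mathcal V^\vee\otimes\mathcal M$. It is thus nonzero whenever $\mathcal M\ne0$, so $\mathcal P$ is a projective generator.

Consequently, our category is equivalent to that of finitely generated modules over the $R_0$-order $\Lambda_0=\operatorname{End}(\mathcal P)$. Second syzygies on $\mathcal U$ are locally free, so $\Lambda_0$ has global dimension at most 2. The algebra $\Lambda_0\otimes_{R_0}F$ represents the Brauer class of $A$. We take $\Lambda=\Lambda_0\otimes_{R_0}R$.
\end{proof}

From now on we replace $A$ by $\Lambda\otimes_RF$. This changes neither $SK_1(A)$ nor $\cZ_A$.

For a ring $B$, let $\bK(B)$ be its nonconnective $K$-theory spectrum with coefficients in $\QZ$. Its homotopy groups fit into exact sequences
\begin{equation}\label{eq:bock}
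0\to K_i(B)\otimes\QZ\to\bK_i(B)\to K_{i-1}(B)\{\ell\}\to0.
\end{equation}
Let $\bL(B)$ be the Bousfield localization of $\bK(B)$ with respect to complex topological $K$-theory. Let $\Phi(B)$ be the homotopy fiber of $\bK(B)\to\bL(B)$, so that there is a long exact sequence
$$\cdots\to\bK_{i+1}(B)\to\bL_{i+1}(B)\to\Phi_i(B)\to\bK_i(B)\to\bL_i(B)\to\cdots.$$
We use the same notation for abelian categories of modules. This localization is smashing, so fiber sequences and direct sum decompositions of $\bK$ are inherited by $\Phi$. We need the following facts. In the first two, $E$ is a field of characteristic $p$ with $\cd_\ell E<\infty$ and with separable closure $E^s$.

\begin{enumerate}
\item[(K1)] \emph{Descent} \cite{Tho}, \cite[Thm. 7.14]{CM}. For a central simple $E$-algebra $B$, there is a spectral sequence
$$H^s(E,\QZ(j))\Rightarrow\bL_{2j-s}(B).$$
The coefficients are the groups $\bL_{2j}(B_{E^s})$, identified with $\bL_{2j}(E^s)$ by Morita equivalence. By naturality, the transfer for a finite separable extension induces corestriction on the initial terms, and the map $\bL(E)\to\bL(B)$ induces multiplication by $\deg B$.

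\item[(K2)] \emph{The Quillen-Lichtenbaum theorem} \cite{RO}, \cite{CM}. The map $\bK_i(E)\to\bL_i(E)$ is bijective for $i\geq\max(\cd_\ell E-1,0)$. For $i=1$ it is always injective, since its composite with the edge map to $H^1(E,\QZ(1))$ is the Kummer isomorphism.

\item[(K3)] \emph{Excision} \cite[1.6, 2.1, 2.3]{Wei}. On associative $\F_p$-algebras, $\bK$ is unchanged by passing to the quotient by a nilpotent ideal. If $B\to B'$ maps an ideal $\mathfrak c$ bijectively onto an ideal of $B'$, then $\bK$ takes the square formed by $B$, $B'$, $B/\mathfrak c$ and $B'/\mathfrak c$ to a homotopy cartesian square.
\end{enumerate}

In particular, if $B$ is a finite-dimensional $\F_p$-algebra, then $\Phi_i(B)=0$ for $i\ge0$. Indeed, (K3) and Wedderburn's theorems reduce this to the case of a finite field, where (K2) applies.

If $\cd_\ell E\le3$ and $B$ is central simple over $E$, then (K1) gives an exact sequence
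\begin{equation}\label{eq:L2}
0\to H^2(E,\QZ(2))\to\bL_2(B)\to\bL_2(B_{E^s})=(E^s)^\times\{\ell\}.
\end{equation}
The composite $\bK_2(B)\to\bL_2(B)\to(E^s)^\times\{\ell\}$ is the map to $K_1(B)\{\ell\}$ followed by the reduced norm. Taking $B=E$ and using (K2), we see that $K_2(E)\otimes\QZ$ maps isomorphically onto the subgroup $H^2(E,\QZ(2))$ of $\bL_2(E)$.

Much more than the following lemma is now known about division algebras over global fields \cite{Mat}. The part we need has a short proof.

\begin{lem}\label{lem:global}
Let $B$ be a central simple algebra over a global field $E$ of characteristic $p$. Then $\Phi_1(B)=\Phi_2(B)=0$.
\end{lem}

\begin{proof}
We show that $\bK_i(B)\to\bL_i(B)$ is injective for $i=1$, bijective for $i=2$, and surjective for $i=3$. Recall that $\cd_\ell E=2$ and that $\Nrd:K_1(B)\to E^\times$ is bijective \cite{Yan}. Recall also that $K_2$ of a global field is a torsion group. It follows that $K_2(B)$ is torsion, and that $H^2(E',\QZ(2))=0$ for every finite extension $E'/E$.

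For $i=1$, we have $\bK_1(B)=E^\times\otimes\QZ$. Let $E'$ be the function field of $\SB(B)$. The group $E'^\times/E^\times$ is free, so $\bK_1(B)$ injects into $\bK_1(B_{E'})=\bK_1(E')$. The latter injects into $\bL_1(E')$ by (K2).

For $i=2$, the reduced norm identifies $\bK_2(B)$ with $E^\times\{\ell\}$, by \eqref{eq:bock}. By \eqref{eq:L2}, the group $\bL_2(B)$ embeds compatibly into $E^\times\{\ell\}$.

For $i=3$, we have $\bL_3(B)=H^1(E,\QZ(2))$. Let $E'/E$ be a finite Galois extension with group $G$ which splits $B$. The map $\bK_3(B_{E'})\to\bL_3(B_{E'})$ is bijective by (K2). It thus suffices to show that the corestriction $H^1(E',\QZ(2))\to H^1(E,\QZ(2))$ is onto. Its cokernel embeds into $H^2(E,J\otimes\QZ(2))$, where $J$ is the augmentation ideal of $\Z[G]$. Now $J$ is a quotient of a free $\Z[G]$-module and $\cd_\ell E=2$. So this group is a quotient of a sum of copies of $H^2(E',\QZ(2))=0$.
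\end{proof}

\begin{lem}\label{lem:curve}
We have $\Phi_2(\Lambda/I\Lambda)=0$.
\end{lem}

\begin{proof}
By Noether normalization for $R/I$, the ring $\Lambda/I\Lambda$ is a finite algebra over a polynomial ring $k[x]$. By (K3), we may replace it with its quotient $B$ by the largest nilpotent ideal. Then $B_0=B\otimes_{k[x]}k(x)$ is semisimple. The integral closure of $k[x]$ in the center of $B_0$ is finite over $k[x]$. Hence the image of $B$ lies in a maximal order $\Gamma\subset B_0$, which is hereditary \cite[10.4, 21.4]{Rei}.

The simple $\Gamma$-modules which are $k[x]$-torsion are finite. Localization and d\'evissage \cite{Qui} therefore show that $\Phi_2(\Gamma)$ injects into $\Phi_2(B_0)$, which is zero by Lemma~\ref{lem:global}.

Choose $0\ne c\in k[x]$ such that $c$ kills the torsion of $B$ and $c\Gamma$ lies in the image of $B$. Let $\mathfrak b\subset B$ be the preimage of $c\Gamma$. The ideal $\mathfrak c=c\mathfrak b$ maps bijectively onto $c^2\Gamma$. By (K3) there is an exact sequence
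$$\Phi_3(\Gamma/c^2\Gamma)\to\Phi_2(B)\to\Phi_2(\Gamma)\oplus\Phi_2(B/\mathfrak c).$$
The rings $\Gamma/c^2\Gamma$ and $B/\mathfrak c$ are finite, so the outer terms vanish.
\end{proof}

\begin{prop}\label{prop:red}
Every class in $SK_1(A)$ is represented by an element of $1+I\Lambda$.
\end{prop}

\begin{proof}
Let $x\in SK_1(A)$. Since $nx=0$, it lifts to an element $\tilde x\in\bK_2(A)$. We have $\cd_\ell F=3$ and $\Nrd(x)=1$. So by \eqref{eq:L2}, the image of $\tilde x$ in $\bL_2(A)$ lies in $H^2(F,\QZ(2))$. This group is isomorphic to $K_2(F)\otimes\QZ$, and is in particular divisible. By (K1), the composite
$$K_2(F)\otimes\QZ\to K_2(A)\otimes\QZ\to H^2(F,\QZ(2))\subset\bL_2(A)$$
is $\deg A$ times an isomorphism, hence surjective. We may therefore change $\tilde x$ by an element of $K_2(A)\otimes\QZ$ so that its image in $\bL_2(A)$ is zero. In other words, $x$ lies in the image of the natural map $\Phi_2(A)\to K_1(A)$.

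Let $\mathcal T$ be the category of finitely generated $\Lambda$-modules which are $R$-torsion. Since $\Lambda$ has finite global dimension, localization gives an exact sequence
$$\Phi_2(\Lambda)\to\Phi_2(A)\to\Phi_1(\mathcal T).$$
Let $\mathcal T_0\subset\mathcal T$ consist of the modules supported in codimension 2. By d\'evissage, $\Phi(\mathcal T_0)$ is a sum of spectra $\Phi(B)$ with $B$ a finite field. Similarly, $\Phi(\mathcal T/\mathcal T_0)$ is a sum of spectra $\Phi(B)$ with $B$ a division algebra which is finite over the function field of a curve on $X$. By Lemma~\ref{lem:global}, we get $\Phi_1(\mathcal T)=0$. Hence $x$ comes from an element of $\Phi_2(\Lambda)$.

Let $y\in K_1(\Lambda)$ be the image of this element. By Lemma~\ref{lem:curve}, $y$ maps to zero in $K_1(\Lambda/I\Lambda)$. Since elementary matrices lift to $\Lambda$, the class $y$ is represented by a matrix congruent to the identity modulo $I\Lambda$. The ideal $I\Lambda$ lies in the Jacobson radical of $\Lambda$. Row operations therefore make this matrix diagonal, with entries in $1+I\Lambda$. The product of these entries represents $x$.
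\end{proof}

\section{Main Result}

It remains to treat the elements of $1+I\Lambda$. They give rise to curves which meet $D$ only in split points, and we first show that families of such curves satisfy the hypothesis of Proposition~\ref{prop:descent}. The last step of the proof follows the classical argument of Artin for Brauer groups of relative curves \cite{Gro}.

\begin{lem}\label{lem:split}
Let $S$ be a smooth $k$-scheme, and let $Z\in\cZ(S)$ have support disjoint from $(D\cap U)\times S$. For every point $s\in S$, there is a smooth morphism $W\to S$ such that $Z|_W\in\cZ_A(W)$ and the fiber $W_s$ has a geometrically connected component.
\end{lem}

\begin{proof}
Let $\Sigma\subset X\times S$ be the support of $Z$. It is proper over $S$, with fibers of dimension at most 1.

\emph{Step 1. The class $\alpha$ extends to $\Sigma$.} The open subscheme $\Sigma^\circ=\Sigma\setminus(Q\times S)$ lies over $X\setminus D$, so $\alpha$ pulls back to it. The points of $Q$ are split. Hence there is an \'etale morphism $X'\to X$, which is an isomorphism over $Q$, such that $\alpha$ vanishes on the preimage of $X\setminus D$. The schemes $\Sigma^\circ$ and $\Sigma'=\Sigma\times_XX'$ form an elementary Nisnevich cover of $\Sigma$, and $\alpha$ vanishes on $\Sigma^\circ\times_\Sigma\Sigma'$. By the Mayer-Vietoris sequence, there is a class $\beta\in H^2(\Sigma,\mu_n)$ which agrees with $\alpha$ on $\Sigma^\circ$.

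\emph{Step 2. There is a finitely generated regular extension $\kappa/k(s)$ such that the restriction of $\beta$ to $\Sigma_\kappa=\Sigma\times_S\Spec\kappa$ is the class of a line bundle.} Choose a regular extension $\Omega/k(s)$ which is pseudo-algebraically closed \cite[\S 13.4]{FJ}. Every algebraic extension of $\Omega$ is again pseudo-algebraically closed \cite[\S 11.2]{FJ}. Over such a field, every geometrically integral variety has a rational point. Let $\Omega'$ be the perfect closure of $\Omega$. Let $C$ be the reduced scheme underlying $\Sigma_{\Omega'}$, and let $\bar C$ be its base change to an algebraic closure.

We claim that $H^2(C,\Gm)=0$. We have $H^2(\bar C,\Gm)=0$ by \cite[\S 1]{Gro}. The group $H^2(\Omega',\mathcal O(\bar C)^\times)$ is a sum of Brauer groups of finite extensions of $\Omega'$, so it is zero. Finally, $\Pic(\bar C)$ is an extension of a permutation lattice by the group of points of a smooth connected algebraic group \cite[\S 9.2]{BLR}. Torsors under such a group are geometrically integral, so $H^1(\Omega',\Pic(\bar C))=0$. The Hochschild-Serre spectral sequence now proves the claim.

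By the Kummer sequence, $\beta|_C$ is the class of a line bundle. The universal homeomorphism $C\to\Sigma_\Omega$ induces isomorphisms on $H^2(-,\mu_n)$ and on $\Pic(-)[1/p]$. Hence the restriction of $\beta$ to $\Sigma_\Omega$ is the class of a line bundle. By continuity, the same holds over a subextension $\kappa\subset\Omega$ which is finitely generated over $k(s)$.

\emph{Step 3. Construction of $W$.} The field $\kappa$ is the function field of a smooth open subset of an affine hypersurface over $k(s)$. Lifting the equation, we obtain a smooth morphism $W\to S$ and a generic point $w$ of $W_s$ with residue field $\kappa$. Let $\Sigma^h=\Sigma\times_S\Spec\mathcal O^h_{W,w}$. By proper base change, $H^2(\Sigma^h,\mu_n)\to H^2(\Sigma_\kappa,\mu_n)$ is bijective. Since $\dim\Sigma_\kappa\le1$, the map $\Pic(\Sigma^h)\to\Pic(\Sigma_\kappa)$ is surjective \cite[Arcata, IV.4.1]{Del}. So $\beta$ is the class of a line bundle on $\Sigma^h$.

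After replacing $W$ by a Nisnevich neighborhood of $w$, we may thus assume that $\beta$ maps to zero in $H^2(\Sigma\times_SW,\Gm)$. The component of $W_s$ containing $w$ is geometrically connected, because $\kappa/k(s)$ is regular. If $y$ is a point of $\Sigma\times_SW$ lying over the generic point of $X$, then the Brauer class of $\beta$ at $y$ is that of $A_{F(y)}$. This algebra is therefore split, and $Z|_W\in\cZ_A(W)$.
\end{proof}

\begin{prop}\label{prop:principal}
If $a\in1+I\Lambda$ and $\Nrd(a)=1$, then $[a]=0$ in $K_1(A)$.
\end{prop}

\begin{proof}
Write $a=1+\sum r_j\lambda_j$ with $r_j\in I$ and $\lambda_j\in\Lambda$. For variables $x_j$, the element $1+\sum x_j\lambda_j$ is integral over the normal domain $R[x_1,x_2,\dots]$. Its reduced norm thus lies in this ring, and it has constant term 1. Substituting $x_j=tr_j$, we find that
$$g(t)=\Nrd(1-t+ta)\in1+IR[t].$$
Since $g(0)=g(1)=1$, we can write $g=1+t(1-t)h(t)$ with $h\in IR[t]$. Consider the function
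$$f=1+t_0t_1h(t_1)$$
on $\Delta^2_F$. It restricts to 1 on the faces $t_0=0$ and $t_1=0$. On the face $t_2=0$, it restricts to $g(t_1)=\Nrd(t_0+t_1a)$.

Let $Z$ be the closure of the divisor of $f$ in $X\times\Delta^2$. The function $f$ is regular in a neighborhood of $(D\cap U)\times\Delta^2$, and it equals 1 on this subscheme. Hence the support of $Z$ is disjoint from $(D\cap U)\times\Delta^2$. As $D\cap U$ is nonempty, $Z$ contains no fiber, so $Z\in\cZ(\Delta^2)$. We have
$$(\partial_0Z)_F=(\partial_1Z)_F=0,\qquad(\partial_2Z)_F=\dv g.$$
By Lemma~\ref{lem:rho}(2), all three faces of $Z$ lie in $\cZ_A(\Delta^1)$, and $\rho(\partial Z)=[a]$.

By Lemmas~\ref{lem:transfers} and~\ref{lem:split}, Proposition~\ref{prop:descent} applies to the image of $Z$ in $(\cZ/\cZ_A)(\Delta^2)$. We can therefore write
$$Z=Z'+\partial\Theta,\qquad Z'\in\cZ_A(\Delta^2),\quad\Theta\in\cZ(\Delta^3).$$
Then $\partial Z=\partial Z'$, and Lemma~\ref{lem:rho}(1) gives $[a]=\rho(\partial Z')=0$.
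\end{proof}

\begin{thm}\label{thm:main}
Let $F$ be a field of transcendence degree at most 2 over $\F_p$, and let $A$ be a central simple $F$-algebra of index prime to $p$. Then $SK_1(A)=0$.
\end{thm}

\begin{proof}
We may assume that $A$ is a division algebra whose degree is a power of a prime $\ell\ne p$. The algebra and any given element of reduced norm 1 are defined over a finitely generated subfield, so we may assume that $F$ is finitely generated. If $F$ is finite or global, the result is classical \cite{Yan}. Otherwise, by resolution of singularities for surfaces, $F$ is as in \S\ref{ss:model}, with $k$ the algebraic closure of $\F_p$ in $F$. The theorem then follows from Propositions~\ref{prop:red} and~\ref{prop:principal}.
\end{proof}

\begin{cor}
Let $F$ and $A$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The norm of $K_1$-zero-cycles is an isomorphism $A_0(\SB(A),K_1)\simeq\Nrd(A^\times)$.
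\item Every $F$-point of $\mathbf{SL}_1(A)$ is $R$-equivalent to the identity.
\item For $m\ge2$, the group $\operatorname{SL}_m(A)$ is generated by elementary matrices. In particular, the Kneser-Tits problem for $\mathbf{SL}_m(A)$ over $F$ has a positive answer.
\end{enumerate}
\end{cor}

\begin{proof}
The isomorphism $A_0(\SB(A),K_1)\simeq K_1(A)$ of \cite{MS} takes the norm to the reduced norm, which gives (1). The group of $R$-equivalence classes in (2) is $SK_1(A)$, by a theorem of Voskresenski\u{\i} \cite{Vos}. The Dieudonn\'e determinant identifies the quotient of $\operatorname{SL}_m(A)$ by its elementary subgroup with $SK_1(A)$, which gives (3).
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} fails in transcendence degree 3, since Platonov \cite{Pla} constructed algebras with $SK_1\neq0$ over $E(x,y)$ for $E$ a global field. Together with Wang's theorem for square-free index, our result covers every algebra over $F$ whose index is not divisible by $p^2$.

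The proof does not reach the remaining $p$-algebras, because Lemma~\ref{lem:order} and the comparison with \'etale $K$-theory require $\ell\ne p$. Nor does it reach function fields of curves over number fields. For those fields, the curves on $X$ would be replaced by curves on an arithmetic surface, and these do not move in families over a finite field.
\end{rem}

\begin{thebibliography}{KMRT}

\bibitem[Bha]{Bha} N. Bhaskhar, \emph{Reduced Whitehead groups of prime exponent algebras over $p$-adic curves}, arXiv:1808.09021.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CM]{CM} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. \textbf{225} (2021).

\bibitem[Del]{Del} P. Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

\bibitem[Dra]{Dra} P. K. Draxl, \emph{Skew fields}, Cambridge University Press, 1983.

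\bibitem[FJ]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gei]{Gei} T. Geisser, \emph{On Suslin's singular homology and cohomology}, Doc. Math., Extra Volume Suslin (2010); arXiv:0912.1168.

\bibitem[Gro]{Gro} A. Grothendieck, \emph{Le groupe de Brauer III}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[KL]{KL} B. Kahn and M. Levine, \emph{Motives of Azumaya algebras}, J. Inst. Math. Jussieu \textbf{9} (2010).

\bibitem[KeS]{KeS} S. Kelly and S. Saito, \emph{Weight homology of motives}, Int. Math. Res. Not. (2017); arXiv:1411.5831.

\bibitem[KS]{KS} M. Kerz and S. Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

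\bibitem[Lie1]{Lie1} M. Lieblich, \emph{Period and index in the Brauer group of an arithmetic surface}, with an appendix by D. Krashen, J. Reine Angew. Math. \textbf{659} (2011).

\bibitem[Lie2]{Lie2} M. Lieblich, \emph{The period-index problem for fields of transcendence degree 2}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem[Mat]{Mat} H. Matsukawa, \emph{Twisted $K$-theory and reduced norms over global and higher local fields}, arXiv:2611.29825.

\bibitem[MVW]{MVW} C. Mazza, V. Voevodsky, and C. Weibel, \emph{Lecture notes on motivic cohomology}, Amer. Math. Soc., 2006.

\bibitem[McF]{McF} P. K. McFaddin, \emph{The group of $K_1$-zero-cycles on the second generalized Severi-Brauer variety of an algebra of index 4}, arXiv:1606.05762.

\bibitem[Mer]{Mer} A. Merkurjev, \emph{Invariants of algebraic groups}, J. Reine Angew. Math. \textbf{508} (1999).

\bibitem[MS]{MS} A. Merkurjev and A. Suslin, \emph{The group of $K_1$-zero-cycles on Severi-Brauer varieties}, Nova J. Algebra Geom. \textbf{1} (1992).

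\bibitem[NS]{NS} Yu. Nesterenko and A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{53} (1989).

\bibitem[Pei]{Pei} Z. Pei, \emph{Reduced unitary Whitehead groups over function fields of $p$-adic curves}, arXiv:2604.06617.

\bibitem[Pla]{Pla} V. P. Platonov, \emph{The Tannaka-Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976).

\bibitem[Qui]{Qui} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Rei]{Rei} I. Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[R\O]{RO} A. Rosenschon and P. A. \O stv\ae r, \emph{Descent for $K$-theories}, J. Pure Appl. Algebra \textbf{206} (2006).

\bibitem[Som]{Som} A. Soman, \emph{On triviality of the reduced Whitehead group over Henselian fields}, arXiv:1609.01403.

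\bibitem[Sus]{Sus} A. Suslin, \emph{$SK_1$ of division algebras and Galois cohomology}, Adv. Soviet Math. 4, Amer. Math. Soc., 1991.

\bibitem[SV]{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. \textbf{123} (1996).

\bibitem[Tho]{Tho} R. W. Thomason, \emph{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{18} (1985).

\bibitem[Vos]{Vos} V. E. Voskresenski\u{\i}, \emph{Algebraic groups and their birational invariants}, Amer. Math. Soc., 1998.

\bibitem[Wan]{Wang} S. Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. \textbf{72} (1950).

\bibitem[Wei]{Wei} C. Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math. 83, Amer. Math. Soc., 1989.

\bibitem[Yan]{Yan} V. I. Yanchevski\u{\i}, \emph{Commutator subgroups of simple algebras with surjective reduced norm}, Dokl. Akad. Nauk SSSR \textbf{221} (1975).

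\end{thebibliography}

\end{document}
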